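\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\St}{\mathcal S}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dy}{\,{\rm d}y}
\renewcommand{\a}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\title{\Large\textbf{Classification of singularities and creation of point masses in a diffusive aggregation model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify, for all times and all symmetric decreasing data, the singularities of the one-dimensional aggregation equation with kernel $-|x|/2$ and L\'evy diffusion of order $2/3\le\a<1$. Every blowup is of type~II and has a universal profile. Point masses are created and destroyed along a single family of steady states. For generic data this happens finitely many times, with explicit anomalous exponents. The threshold $2/3$ is sharp.
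\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq}
\p_tu+(-\Delta)^{\a/2}u+\nabla\cdot(u\,\nabla K*u)=0,\qquad u(x,0)=u_0(x),
\end{equation}
for the density $u\ge0$ of particles which attract each other and perform L\'evy flights. Biler, Karch and Lauren\c cot \cite{BKL} single out as the basic question whether the competition between these two effects can describe aggregation. For $0<\a<1$ and kernels with a Lipschitz corner at the origin, they show that large, concentrated, even solutions cease to exist in finite time; see also \cite{LR,LS}. Their virial argument proceeds by contradiction. It does not tell what the singularity looks like, whether an aggregate is formed, or how it grows.

We study these questions for $d=1$ and $K(x)=-|x|/2$, a kernel covered by \cite{BKL}. Then \eqref{eq} is the fractional Keller--Segel model of \cite{E,BC}, and $v=-K'*u$ solves the fractal Burgers equation \cite{BFW}
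\begin{equation}\label{bur}
v_t=vv_x-\Lambda v,\qquad v_x=u,\qquad \Lambda:=(-\p_x^2)^{\a/2}.
\end{equation}
Point masses of $u$ are shocks of $v$. Smooth solutions are global if $\a\ge1$, while $v_x$ may blow up if $\a<1$, see \cite{ADV,KNS,DDL,BC}. Solutions can be continued as entropy solutions \cite{A}. Alibaud, Droniou and Vovelle \cite{ADV} proved that shocks do appear for large data with the symmetry and convexity assumed below.

The known descriptions of the blowup treat the diffusion as a perturbation. For $\a<2/3$, Chickering, Moreno-Vasquez and Pandya \cite{CMP} and Oh and Pasqualotto \cite{OP} constructed stable blowup modelled on the inviscid equation. For $\a\ge2/3$, the solutions of \cite{OP} are modelled on unstable inviscid profiles and arise from special data. All these singularities are of type~I, that is, $(T-t)\|u(t)\|_\infty$ stays bounded. We know of no classification of the singularities for $\a\ge2/3$, and of no description of the solution just after the blowup.

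\medskip

We give both, for \emph{every} symmetric decreasing initial density and at \emph{every} singular time, with no assumption of closeness to a profile. Near a singularity the solution is always, to leading order, a steady state $Q_{\mu(t)}$. This state is bounded in density for $\mu<0$, has a power singularity for $\mu=0$, and carries a point mass for $\mu>0$. The function $\mu$ is differentiable at its zeros, and this determines both the rate of blowup and the growth of the aggregate.

The proof rests on two observations. First, $v^{2/3}|v_{xx}|^{1/3}$ is a supersolution of the linearized equation. It therefore controls $v_t$, and for $\a\ge2/3$ this makes the evolution quasi-stationary at small scales. Second, in the variable $\log x$ the stationary equation is a conservation law with a monotone flux, which allows us to find all the steady states.

Several ideas come from earlier work. Comparing $v_t$ with an auxiliary function is in the spirit of Friedman and McLeod \cite{FM}. Our derivative estimates use the nonlinear lower bound of Constantin and Vicol \cite{CV}. Type~II rates governed by a singular steady state go back to Herrero and Vel\'azquez \cite{HV}, and singular steady states of the fractional Keller--Segel model appear in \cite{BZ}. Radial blowup for the classical planar Keller--Segel system is classified in \cite{Mi,BuC}.

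\medskip

\noindent{\bf Notation.} Positive constants are denoted by $C$ and $c$. We write $f_\pm=\max\{\pm f,0\}$. A function given on $(0,\infty)$ is extended as an odd function before $\Lambda$ is applied to it, except for densities, which are even.

\section{Main results}

Let $\X$ be the set of even functions $u_0\in L^1(\R)$, $u_0\not\equiv0$, which are nonincreasing on $(0,\infty)$ and smooth with bounded derivatives. We give $\X$ the topology of $L^1\cap W^{1,\infty}$ and put $M=\int u_0$.

By a \emph{solution} we mean a bounded function $v$, odd in $x$ and smooth on $(0,\infty)\times[0,\infty)$, which is nonnegative and concave in $x>0$, satisfies \eqref{bur} for $x>0$, and has $v(x,0)=\int_0^xu_0$. Nothing is prescribed at $x=0$. By Lemma~\ref{ex} there is exactly one solution, and it is the vanishing viscosity limit. It extends the classical solution beyond its blowup time. We set
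$$
m(t)=v(0+,t),\qquad u=v_x,\qquad z=-v_{xx}\qquad(x>0),
$$
so that the particles are distributed according to $2m(t)\delta_0+u(|x|,t)\,{\rm d}x$. A time $t$ is called \emph{regular} if $m(t)=0$ and $u(0+,t)<\infty$, and \emph{singular} if $m(t)=0$ and $u(0+,t)=\infty$. At all other times there is a point mass.

For $-2<b<1+\a$ and $x>0$ one has the classical formula
\begin{equation}\label{lam}
\Lambda x^b=\lambda(b)x^{b-\a},\qquad
\lambda(b)=2^\a\frac{\Gamma(\frac{1+\a-b}2)\,\Gamma(\frac{2+b}2)}{\Gamma(\frac{1-b}2)\,\Gamma(\frac{2+b-\a}2)}.
\end{equation}
We put $\lambda_0=\lambda(0)$ and $\kappa=\lambda(1-\a)/(1-\a)$. We define $\beta$ and $\g$ by
\begin{equation}\label{beta}
\lambda(\beta)=\kappa(1-\a+\beta),\qquad 0<\beta<(1-\a)^2,\qquad \g=1-\a-\beta;
\end{equation}
see Lemma~\ref{root}. Finally, $\St$ is the set of functions $V\ge0$ in $C^{1,1}_{\rm loc}(0,\infty)$ such that
$$
VV'=\Lambda V,\qquad V'(\infty)=0,\qquad 0\le-V''\le Cx^{-1-\a}\ \text{ for some } C.
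$$

\begin{thm}\label{th1}
Let $2/3\le\a<1$. For each $\mu\in\R$ there is exactly one $Q_\mu\in\St$ such that
$$
Q_\mu(x)=\kappa x^{1-\a}+\mu x^\beta+o(x^\beta)\quad\text{as }x\to\infty,
$$
and $\St$ has no other nonzero element. The family is increasing in $\mu$, and $Q_0=\kappa x^{1-\a}$. There are constants $a_\pm>0$ such that
\begin{align*}
&Q_\mu(0+)=0,\quad Q_\mu'(0+)=a_-|\mu|^{-\a/\g}&&\text{if }\mu<0,\\
&Q_\mu(0+)=a_+\mu^{(1-\a)/\g}&&\text{if }\mu>0.
\end{align*}
\end{thm}

Given a solution, we define $\mu(t)$ by matching it with $Q_\mu$ at the origin. At regular times, $\mu(t)<0$ and $u(0+,t)=Q'_{\mu(t)}(0+)$. At singular times, $\mu(t)=0$. At the remaining times, $\mu(t)>0$ and $m(t)=Q_{\mu(t)}(0+)$. Our principal result is the following.

\begin{thm}\label{th2}
Let $2/3\le\a<1$ and $u_0\in\X$, and let $t_0$ be any singular time.
\begin{description}
\item[(a)] As $(x,t)\to(0+,t_0)$, from both sides in time,
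$$
\frac{v(x,t)}{Q_{\mu(t)}(x)}\to1,\qquad \frac{u(x,t)}{Q'_{\mu(t)}(x)}\to1 .
$$
In particular, $u(x,t_0)\sim\lambda(1-\a)\,x^{-\a}$ as $x\to0+$.
\item[(b)] The function $\mu$ is differentiable at $t_0$. Thus, as $t\to t_0$,
\begin{align*}
\|u(t)\|_\infty^{-1}&=a_-^{-1}\big(\mu'(t_0)(t-t_0)\big)_-^{\a/\g}+o\big(|t-t_0|^{\a/\g}\big),\\
m(t)&=a_+\big(\mu'(t_0)(t-t_0)\big)_+^{(1-\a)/\g}+o\big(|t-t_0|^{(1-\a)/\g}\big).
\end{align*}
\end{description}
\end{thm}

The blowup time $T$ of a classical solution is a singular time. Since $\a/\g>2$, \emph{every} blowup in the class $\X$ is of type~II, and there is no point mass at time $T$. The exponent $(1-\a)/\g$ lies in $(1,1/\a)$. For $\a=2/3$ the two exponents are approximately $2.28$ and $1.14$.

We call $u_0$ \emph{nondegenerate} if $\mu'(t_0)\ne0$ at all singular times. The next theorem is an analogue of Schaeffer's generic regularity theorem for conservation laws \cite{S}.

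\begin{thm}\label{th3}
Let $2/3\le\a<1$. The nondegenerate data form an open and dense subset of $\X$. For each $u_0\in\X$, the datum $Au_0$ is nondegenerate for almost every $A>0$, and it produces a point mass for all large $A$. A nondegenerate datum has finitely many singular times $T_1<\dots<T_{2k}$, $k\ge0$, and a point mass is present exactly on the intervals $(T_{2j-1},T_{2j})$.
\end{thm}

Hence, generically, the density blows up like $(T_{2j-1}-t)^{-\a/\g}$, and an aggregate of mass proportional to $(t-T_{2j-1})^{(1-\a)/\g}$ is then born. It evaporates at $T_{2j}$ according to the same laws with time reversed. For the eventual regularity of periodic solutions, see \cite{Ki}.

The restriction on $\a$ is sharp. The mechanism below is that of \cite{CMP,OP}; in our class it has a very short proof.

\begin{thm}\label{th4}
Let $0<\a<2/3$ and $u_0\in\X$. For all large $A$, the classical solution with datum $Au_0$ blows up at a finite time $T$, and $(T-t)\|u(t)\|_\infty\to1$.
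\end{thm}

Because of the examples in \cite{OP}, Theorem~\ref{th2} does not extend to all smooth data. We do not treat nonsymmetric data, other kernels, or $d\ge2$.

\section{Pointwise inequalities}\label{sec3}

\subsection{The diffusion operator and two maximum principles}

Let $c_\a$ be the constant in the singular integral defining $\Lambda$. Then $\lambda_0=2c_\a/\a$, and for odd $f$ and $x>0$,
\begin{equation}\label{half}
\Lambda f(x)=\lambda_0x^{-\a}f(x)+\int_0^\infty\big(f(x)-f(y)\big)J(x,y)\dy,
\end{equation}
where
\begin{equation}\label{J}
J(x,y)=c_\a\big(|x-y|^{-1-\a}-(x+y)^{-1-\a}\big)\ge c\,xy\,(x+y)^{-3-\a}.
\end{equation}
The reverse inequality holds, with another constant, if $y\notin(x/2,2x)$.

\begin{lem}\label{root}
The function $\Phi(b)=\lambda(b)-\kappa(1-\a+b)$ has one zero $\beta$ in $[\a-1,1+\a)$. It is positive before $\beta$ and negative after it, and $0<\beta<(1-\a)^2$. Moreover,
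\begin{equation}\label{neg}
\lambda(-s)>(1-s)\lambda_0\qquad\text{for }0<s\le1 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{half}, $\lambda$ is strictly concave. By \eqref{lam}, $\lambda(b)=\lambda(\a-1-b)$ and $\lambda(1)=0$. So $\lambda$ is positive on $(\a-2,1)$ and decreasing on $[0,1+\a)$. Concavity on $[-1,0]$ gives \eqref{neg}. Next, $\Phi(\a-1)=\lambda_0>0$, $\Phi(0)=\lambda_0-\lambda(1-\a)>0$ and $\Phi(1-\a)<0$, so $\beta\in(0,1-\a)$. Concavity on $[\beta,1]$ gives $(1-\beta)\lambda(1-\a)>\a\lambda(\beta)$, which is equivalent to $\beta<(1-\a)^2$.
\end{proof}

In particular,
\begin{equation}\label{num}
2\beta<\g\quad\text{and}\quad\beta<\a-\tfrac12\qquad\text{if }\a\ge\tfrac23 .
\end{equation}

Let $V\ge0$ be concave on $(0,\infty)$ and $O(x^{1-\a})$ at infinity. With $m=V(0+)$ and $z=-V''$ we have
\begin{equation}\label{rep}
V(x)=m+\int_0^\infty\min\{x,y\}z(y)\dy,\qquad V-xV'=m+\int_0^xyz(y)\dy .
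\end{equation}
Integration by parts yields
\begin{align}
\Lambda V-\lambda_0mx^{-\a}&=\frac{c_\a}\a\int_0^\infty\Big(\frac{\sgn(x-y)}{|x-y|^\a}+\frac1{(x+y)^\a}\Big)V'(y)\dy\label{LV}\\
&=\frac{c_\a}{\a(1-\a)}\int_0^\infty\big((x+y)^{1-\a}-|x-y|^{1-\a}\big)z(y)\dy .\notag
\end{align}
The last bracket is comparable to $\min\{x,y\}\max\{x,y\}^{-\a}$. Hence, writing $IV(x)=\int_0^x\Lambda V$,
\begin{equation}\label{IV}
0\le\Lambda V\le Cx^{-\a}V,\qquad c\,x^{1-\a}(V-xV')\le IV\le Cx^{1-\a}V.
\end{equation}
Also, $IV(x)=x^{1-\a}\int_0^\infty k(y)V(xy)\dy$, where
\begin{equation}\label{k}
k(y)=\frac{c_\a}\a\Big(\frac2{y^\a}+\frac{\sgn(1-y)}{|1-y|^\a}-\frac1{(1+y)^\a}\Big).
\end{equation}

The following comparison principle needs no boundary condition at $x=0$.

\begin{lem}\label{comp}
Let $0<R\le\infty$. On $(0,R)\times[t',t'']$, let $P\ge0$ be bounded and let $E\le P/x$. Let $f$ be continuous for $0<x\le R$, nonnegative for $t=t'$ and for $x\ge R$, and such that $f\ge-C(1+x^{-a})$ for some $a<2-\a$. Suppose that $f$ is $C^1$ and
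$$
f_t\ge Pf_x+Ef-\Lambda f
$$
near every point where $f<0$. Then $f\ge0$.
\end{lem}

\begin{proof}
Let $W_0=e^{Dt}(x+x^{\a-2})$ with $D=2\sup P+1$. We have $\Lambda W_0=0$ and $P\p_xW_0+EW_0\le2Pe^{Dt}<\p_tW_0$. If $f+\eta W_0$, $\eta>0$, is not positive everywhere, it has a first zero, and this zero lies in $(0,R)$. There its time derivative is nonpositive, its space derivative vanishes, and $\Lambda(f+\eta W_0)\le0$. This contradicts the differential inequalities. Let $\eta\to0$.
\end{proof}

The difference of two solutions satisfies this linear equation with $P=(v+\tilde v)/2$ and $E=P_x\le P/x$. Consequently, solutions are unique, and
\begin{equation}\label{dep}
|v-\tilde v|\le\|u_0-\tilde u_0\|_1\,W_0 .
\end{equation}

\begin{lem}\label{grad}
Let $0\le\e\le1$ and $P\ge0$. Let $F$ be smooth on $\R\times[t',t'']$ with $|F|\le D_0$. Suppose that $f=F_x$ tends to $0$ as $x\to+\infty$, uniformly in $t$, and that for $x>2$,
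$$
|f(x,t')|\le D_0,\qquad |f_t-Pf_x-\e f_{xx}+\Lambda f|\le D_0(1+|f|+Px^{-2}).
$$
Then $|f|\le C(\a,D_0)$ for $x\ge3$.
\end{lem}

\begin{proof}
Let $\omega=1+x^{-1}+(x-2)^{-2/\a}$ for $x>2$, and let $D>D_0+1$. Suppose that $|f|$ reaches $D\omega$ for the first time at $(x,t)$, say with $f>0$. Put $h=\min\{1,x-2\}$. At this point $f_t\ge0$, $f_x\le-Dx^{-2}$ and $f_{xx}\le Ch^{-2}f$.

Let $r=D_1h^{2/\a}/D$ with $D\ge2D_1$. Then $r\le hD_1/D$ and $f(x)\ge D_1/r$. Split the singular integral $\Lambda f(x)$ by a smooth cutoff at distance $r$ from $x$. In the near part use $f(y)\le D\omega(y)\le f(x)(1+C|y-x|/h)$. In the far part integrate $f(y)=F_x(y)$ by parts. This gives
$$
\Lambda f(x)\ge r^{-\a}f(x)\big(c-Cr/h\big)-CD_0r^{-1-\a}\ge\tfrac c2\,(D/D_1)^\a h^{-2}f(x),
$$
if first $D_1$ and then $D$ are chosen large. For large $D$ the equation now gives $f_t<0$, a contradiction.
\end{proof}

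We apply Lemma~\ref{grad} to the rescaled solutions
$$
v_r(x,t)=r^{\a-1}v(rx,r^\a t),
$$
and to functions $F=\zeta G$, where $\zeta$ is smooth, $\zeta=0$ for $x\le1$ and $\zeta=1$ for $x\ge3/2$. For $x>2$, the term $\p_x\Lambda((1-\zeta)G)$ is an integral of $G$ against a smooth kernel, and it is put on the right-hand side.

\begin{lem}\label{ex}
For $0<\a<1$ and $u_0\in\X$ there is a unique solution, and $0\le v\le M/2$ for $x>0$. All its derivatives are bounded on $\{x\ge\delta\}$ for each $\delta>0$.
\end{lem}

\begin{proof}
Add $\e v_{xx}$ to the right-hand side of \eqref{bur}. The resulting equation has a global smooth odd solution. The maximum principle, applied to $v$, $v_x$ and the odd function $v_{xx}$, shows that $0\le v\le M/2$ and that $v$ is concave for $x>0$. Hence $0\le v_x\le M/(2x)$.

Suppose that $\p_xv,\dots,\p_x^kv$ are bounded on $\{x\ge r\}$, uniformly for small $\e$. Lemma~\ref{grad} with $P=v_r$ and $G=\p_x^kv_r$ bounds $\p_x^{k+1}v$ on $\{x\ge3r\}$. Indeed, the other terms in the differentiated equation are $O(1+|f|)$, and the contribution of $(1-\zeta)G$ is controlled by $\|v\|_\infty$ after integration by parts. Time derivatives are bounded through the equation. We conclude by letting $\e\to0$.
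\end{proof}

Differentiating \eqref{bur} twice, and separating the jump $m\sgn x$ from $v$, we find for $x>0$
\begin{equation}\label{zeq}
z_t=vz_x+3uz-\Lambda z+\a(\a+1)\lambda_0\,m\,x^{-2-\a},
\end{equation}
with $\Lambda z$ given by \eqref{half}. The function $v_t$ solves $f_t=Lf$, where
$$
Lf:=(vf)_x-\Lambda f .
$$
By \eqref{IV}, $|v_t|\le C(x^{-1}+x^{-\a})$.

\subsection{The basic estimate}

From now until Section~\ref{small} we assume $2/3\le\a<1$. Fix $N\ge1$. We consider data such that
\begin{equation}\label{adm}
\|u_0\|_1+\|u_0\|_\infty+\|u_0'\|_\infty\le N,\qquad u_0(0)\ge1/N,
\end{equation}
and, unless stated otherwise, times $t\in[t_1,N]$, where $t_1=1/(4N)$. Constants in estimates of solutions depend only on $\a$ and $N$.

The maximum principle for the viscous approximations gives $m=0$ and $u+z\le C$ for $t\le2t_1$. So $|v_t|\le Cx$ and $|u_t|+|v_{tt}|\le C$ at $t=t_1$. By \eqref{IV}, $v_t\ge-Cx^{-\a}v$. Therefore $v(1,t)\ge c$, and by concavity $v\ge cx$ on $(0,2]$.

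\begin{lem}\label{loc}
Let $\delta\le1$ and $\omega\ge0$. Assume that $W\ge0$ everywhere, $W\ge cx$ on $(0,2\delta]$, and $W_t-LW\ge c(x+\omega)$ on $(0,\delta)$. Let $f$ be smooth for $x>0$ with $|f|\le C(1+x^{-a})$, $a<2-\a$. If $|f_t-Lf|\le C\omega$ and $|f(\cdot,t_1)|\le CW(\cdot,t_1)$ on $(0,\delta)$, then $|f|\le C'W$ on $(0,\delta)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{comp} with $R=\delta$ to $(C'W\pm f){\bf 1}_{(0,2\delta)}$. On $(0,\delta)$, the truncation increases $\Lambda W$, and it changes $\Lambda f$ by $O(x)$.
\end{proof}

\begin{lem}\label{zlow}
We have $z\ge cx$ on $(0,2]$.
\end{lem}

\begin{proof}
In \eqref{rep}, the range $y>R\ge1$ contributes at most $M/(2R)$ to $v(1,t)$. Hence, for $0\le t\le N$,
$$
m+\int_0^\infty y(3+y)^{-3-\a}z\dy\ge c.
$$
Let $\varphi$ be smooth and odd, with $\varphi=x$ on $[0,2]$, $\varphi\ge0$ on $[2,3]$ and $\varphi=0$ on $[3,\infty)$. Then $\varphi+|\Lambda\varphi|-v\varphi'\le Cx$. Suppose that $f=z-\eta t\varphi$ is negative somewhere on $(0,\infty)\times[0,N]$. It then attains its minimum at a point with $0<x<3$ and $t>0$. At this point \eqref{zeq}, \eqref{half} and \eqref{J} give
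$$
0\ge f_t\ge cx\Big(m+\int_0^\infty y(3+y)^{-3-\a}f\dy\Big)-C\eta x\ge(c-C\eta)x .
$$
This is impossible for small $\eta$.
\end{proof}

\begin{prop}\label{key}
There is $\theta\in(0,1/3)$ such that, with $\e_0=\a-2\theta>0$,
\begin{equation}\label{k1}
|v_t|\le Cv^{1-\theta}z^\theta,\qquad |v^2-m^2-2Iv|\le Cx^{1-\a+\e_0}v\qquad(x\le1).
\end{equation}
Moreover, for all $x>0$,
\begin{equation}\label{k2}
v-m\le Cx^{1-\a},\qquad u\le Cx^{-\a},\qquad z\le C(1+x^{-1-\a}).
\end{equation}
\end{prop}

\begin{proof}
Let $1/4\le\theta\le1/3$, $\Psi=v^{1-\theta}z^\theta$ and $\xi=\sqrt{z/v}$. By \eqref{bur}, \eqref{zeq} and \eqref{half}, on $(0,2)$,
\begin{multline*}
\frac{\Psi_t-L\Psi}\Psi=(3\theta-1)u+\theta\a(\a+1)\lambda_0\frac{m}{x^{2+\a}z}\\
+\int_0^\infty\Big((1-\theta)\frac{v(y)}{v(x)}+\theta\frac{z(y)}{z(x)}-\frac{\Psi(y)}{\Psi(x)}\Big)J(x,y)\dy .
\end{multline*}
The inequality between the means gives $1-\theta+\theta\varrho^2-\varrho^{2\theta}\ge\theta(\varrho-1)^2$. With $\varrho=\xi(y)/\xi(x)$ we obtain
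\begin{equation}\label{Psi}
\Psi_t-L\Psi\ge\big((3\theta-1)u+c\,\mathcal D\big)\Psi,
\end{equation}
where
$$
\mathcal D(x)=\frac1{z(x)}\Big(\frac m{x^{2+\a}}+\int_0^\infty v(y)\big(\xi(y)-\xi(x)\big)^2J(x,y)\dy\Big).
$$
Whenever the right-hand side of \eqref{Psi} is nonnegative, Lemmas~\ref{zlow} and~\ref{loc}, with $W=e^t\Psi$ and $\omega=0$, give $|v_t|\le C\Psi$ on $(0,1]$. By H\"older's inequality and \eqref{rep}, it then follows that
\begin{equation}\label{int}
\tfrac12|v^2-m^2-2Iv|=\Big|\int_0^xv_t\Big|\le Cv^{1-\theta}\Big(\int_0^xyz\dy\Big)^\theta x^{1-2\theta}\le Cx^{1-2\theta}v .
\end{equation}

\emph{Step 1.} Take $\theta=1/3$. Since $1/3\ge1-\a$, \eqref{int} and \eqref{IV} give $(v-m)v\le Cx^{1-\a}v$ on $(0,1]$. Together with $v\le M/2$ and $xu\le v-m$, this proves the first two bounds in \eqref{k2}. For the third, apply Lemma~\ref{grad} with $P=v_r$ and $G=\p_xv_r$, $r\le1$. The source in the equation for $f=\p_x^2v_r$ is $O(1+|f|+v_r(0+)x^{-2})$, the last term coming from the point mass, and $v_r(0+)\le P$.

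\emph{Step 2.} We claim that $\mathcal D\ge cu$. By \eqref{Psi}, we can then take some $\theta<1/3$, which proves \eqref{k1}. Let $w=v/x$. Fix $x$, and choose $r\ge2x$ with $w(r)=w(x)/2$. Write $\xi_0=\xi(x)$, so that $z(x)=\xi_0^2\,xw(x)$.

Suppose first that $r\xi_0\ge1/4$. On $[8r,16r]$ we have $J\ge cxr^{-2-\a}$, and
$$
\int_{8r}^{16r}v(\xi-\xi_0)^2\ge\frac{\xi_0^2}2\int_{8r}^{16r}v-\int_{8r}^{16r}z\ge v(8r)\Big(4r\xi_0^2-\frac1{8r}\Big)\ge r^2\xi_0^2w(x).
$$
Hence $\mathcal D\ge cr^{-\a}$.

Suppose next that $r\xi_0<1/4$, and put $\chi(y)=\min\{1,y/x\}$. For $y\le r$ we have $J\ge cxr^{-2-\a}\chi$. By \eqref{rep}, $w(x)/2=w(x)-w(r)\le m/x+\int_0^r\chi z$. Thus
$$
\frac mx+\int_0^r\chi v(\xi-\xi_0)^2\ge\frac{w(x)}4-\xi_0^2\,rv(r)\ge\frac{w(x)}8 ,
$$
and $\mathcal D\ge cr^{-2-\a}\xi_0^{-2}\ge cr^{-\a}$ again.

It remains to see that $u(x)\le Cr^{-\a}$. If $r\le4x$, this follows from \eqref{k2}. If $r>4x$, then $v(r)\ge2v(x)\ge2m$, so $u(x)\le2w(r)\le4(v(r)-m)/r\le Cr^{-\a}$.
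\end{proof}

We now introduce the scale invariant quantities
$$
g=x^{\a-1}v,\qquad p=x^\a u .
$$

\begin{lem}\label{inner}
There are $c_0\in(0,\kappa)$ and $\delta_0>0$ such that, for $x\le\delta_0$,
\begin{equation}\label{ode}
0\le1-xu/v\le C(g+x^{\e_0}),
\end{equation}
and the following hold.
\begin{description}
\item[(i)] $g(x')\ge\min\{g(x),c_0\}$ for $x\le x'\le\delta_0$.
\item[(ii)] If $g(x)\le c_0$, then $m=0$ and $0\le\log\big(xu(0+)/v(x)\big)\le C(g(x)+x^{\e_0})$.
\end{description}
The same is true for nonzero elements of $\St$, with $\delta_0=\infty$ and without the terms $x^{\e_0}$.
\end{lem}

\begin{proof}
Inequality \eqref{ode} follows from \eqref{k1} and the lower bound for $Iv$ in \eqref{IV}. Since $xg_x/g=\a-(1-xu/v)$, we get $xg_x\ge\a g/2$ wherever $g\le c_0$ and $x\le\delta_0$. This proves (i). In case (ii) it gives $g(y)\le g(x)(y/x)^{\a/2}$ for $y\le x$. Now integrate $-y\p_y\log(v/y)=1-yu/v$ over $(0,x)$ with respect to ${\rm d}y/y$. For steady states use $V^2-m^2=2IV$ instead of \eqref{k1}.
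\end{proof}

By \eqref{k2}, $m$ is continuous. By (ii), the set of regular times is open and $u$ is locally bounded on it. Hence the singular times form a closed set, and the blowup time of a classical solution is singular. At a singular time, $g>c_0$ on $(0,\delta_0]$.

\section{Steady states}\label{sec4}

An element of $\St$ satisfies $V-V(0+)\le Cx^{1-\a}$, and the equation is equivalent to $V^2-V(0+)^2=2IV$. The set $\St$ is invariant under $V\mapsto V_r=r^{\a-1}V(r\,\cdot)$. A family with bounded $V(0+)$ and a common bound on $x^{1+\a}V''$ is relatively compact in $\St$. Here and below, convergence is uniform on bounded sets and in $C^1_{\rm loc}(0,\infty)$. In the same way, Proposition~\ref{key} gives:

\medskip
\noindent{\bf (C)} \emph{Let $v_n$ be solutions satisfying \eqref{adm}, $t_n\in[t_1,N]$, $r_n\to0$ and $m_n(t_n)=O(r_n^{1-\a})$. Then a subsequence of $r_n^{\a-1}v_n(r_n\,\cdot,t_n)$ converges to an element of $\St$.}
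\medskip

Regard $g=x^{\a-1}V$ and $p=x^\a V'$ as functions of $s=\log x$. By \eqref{LV}, the stationary equation reads
\begin{equation}\label{peq}
g\,(p-\lambda_0)=\mathcal Bp,\qquad \mathcal Bf(s):=\int_\R B(\tau)f(s+\tau)\,{\rm d}\tau,
\end{equation}
where
$$
B(\log y)=\frac{c_\a}\a\,y^{1-\a}\Big(\frac{\sgn(1-y)}{|1-y|^\a}+\frac1{(1+y)^\a}-2\cdot{\bf 1}_{y<1}\Big).
$$
Write $(1-y)^{-\a}=\sum_{n\ge0}a_ny^n$, so that $a_n>0$. Up to the factor $2c_\a/\a$, the function $B(\log y)$ equals $\sum_{n\ge2,\ \rm even}a_ny^{n+1-\a}$ for $y<1$, and $-\sum_{n\ \rm odd}a_ny^{1-2\a-n}$ for $y>1$. So $B$ is integrable and $B'>0$ on both half-lines. Testing with $V=x^{1-\a}$ gives
$$
\int B=\frac{\lambda(1-\a)-\lambda_0}{1-\a}<0 .
$$
For bounded Lipschitz functions $f$,
$$
(\mathcal Bf)'=\mathcal Af:=\int_\R\big(f(s)-f(s+\tau)\big)B'(\tau)\,{\rm d}\tau,
$$
and $\mathcal Af$ is continuous. In particular, $p\in C^1$ if $V\ne0$.

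\begin{lem}\label{rig}
Every $V\in\St$ satisfies $x^\a V'\le\lambda_0$. If $V(0+)=0$ and $\inf g>0$, then $V=\kappa x^{1-\a}$.
\end{lem}

\begin{proof}
Let $V\ne0$ and $h=p-\lambda_0$. Then
\begin{equation}\label{flux}
gh-\mathcal Bh=\lambda_0\int B<0,\qquad (gh)'=\mathcal Ah .
\end{equation}
We cannot have $h\ge0$ everywhere. Indeed, the mean of $gh-\mathcal Bh$ over a long interval would then be at least $o(1)$, because $\int B<0$.

Consider $j=gh_+-\mathcal Bh_+$, which is bounded by \eqref{flux}. Almost everywhere,
$$
j'(s)={\bf 1}_{h(s)>0}\int h_-(s+\tau)B'(\tau)\,{\rm d}\tau+{\bf 1}_{h(s)\le0}\int h_+(s+\tau)B'(\tau)\,{\rm d}\tau\ge0 .
$$
If $j$ is constant, then $h$ does not change sign, so $h\le0$ and $j=0$.

We claim that $j(\pm\infty)=0$. Suppose that $V(0+)>0$ and $s\to-\infty$. Then $g\to\infty$, so $h\to0$ and $gh\to\lambda_0\int B$. Thus $h_+$ vanishes near $-\infty$, and $j(-\infty)=0$. In the other cases, a sequence of translates converges to an element of $\St$ whose function $j$ equals the constant $j(\pm\infty)$. This constant is zero by the previous paragraph, or trivially if the limit is $V=0$. Hence $j\equiv0$ and $h\le0$.

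Now let $V(0+)=0$ and $\inf g>0$. Then $(1-\a)g(s)$ is a weighted average of $p$ over $(-\infty,s)$, and $g'=p-(1-\a)g$. Translating along a maximizing sequence of $p$, we obtain a nonzero solution for which $p$ attains its maximum. At that point $g'h=\mathcal Ap$ by \eqref{flux}, while $g'\ge0$, $h\le0$ and $\mathcal Ap\ge0$. So $\mathcal Ap=0$, and this limiting $p$ is constant. The only nonzero constant solution is $\lambda(1-\a)$, whence $\sup p=\lambda(1-\a)$. At a minimum $g'\le0$ and $\mathcal Ap\le0$, and the same argument gives $\inf p=\lambda(1-\a)$.
\end{proof}

The next lemma serves both for steady states and for solutions of \eqref{bur}. We write $Q_0=\kappa x^{1-\a}$.

\begin{lem}\label{exp}
Let $\g<\nu\le\a$. There is $\e_1=\e_1(\a,\nu)>0$ with the following property. Let $V$ be continuous, $0\le V\le D(1+x^{1-\a})$, $0\le m\le D$, $R\ge1$ and $0<\eta\le1$. Assume that, for $x\ge R$,
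$$
|V^2-m^2-2IV|\le\eta x^{1-\a+\beta+\nu},\qquad |V-Q_0|\le\e_1x^{1-\a}+\eta x^{\beta+\nu}.
$$
Then there is a number $\Theta$ such that $H=x^{-\beta}(V-Q_0)$ satisfies
$$
|H-\Theta|\le C(x^{-\g/2}+\eta x^\nu)\quad(x>0),\qquad|\Theta|\le C,
$$
where $C=C(\a,\nu,D,R)$.
\end{lem}

\begin{proof}
For $\a-1<{\rm Re}\,b<1+\a$, let $\hat k(b)=\int_0^\infty k(y)y^b\dy=\lambda(b)/(b+1-\a)$. Expanding \eqref{k} in powers of $y$ and of $1/y$, we find
$$
\hat k(b)=\lambda_0\sum_{n\ge0}\frac{a_n}{b-b_n},
$$
with $b_n=n-1+\a$ for even $n$ and $b_n=-1-n$ for odd $n$. So $\hat k(b)$ is real only for real $b$, and there $\hat k'<0$. Hence $\kappa-\hat k$ has exactly one zero, $b=\beta$, and it is simple.

Let $n(y)=\int_0^yk(r)r^\beta\,{\rm d}r$ for $y<1$, and $n(y)=-\int_y^\infty k(r)r^\beta\,{\rm d}r$ for $y>1$. Put
$$
f(x)=\kappa H(x)-\int_0^\infty k(y)y^\beta H(xy)\dy,\qquad G(x)=\int_0^\infty n(y)H(xy)\frac{{\rm d}y}y .
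$$
Since $\hat k(\beta)=\kappa$, we have $xG'=f$.

Consider the algebra of operators $H\mapsto aH+\int\varrho(y)H(xy)\dy/y$ with
$$
\int_0^\infty|\varrho(y)|\max\{y^{-\g},y^\a\}\frac{{\rm d}y}y<\infty .
$$
By the Wiener--Gelfand theorem \cite{GRS}, such an operator is invertible in this algebra if $a\ne0$ and its symbol $a+\int\varrho(y)y^\zeta\dy/y$ has no zero in the strip $-\g\le{\rm Re}\,\zeta\le\a$. The operator $H\mapsto f+G$ belongs to the algebra, with $a=\kappa$. Its symbol $(1+1/\zeta)(\kappa-\hat k(\beta+\zeta))$ does not vanish in the strip. Therefore
\begin{equation}\label{inv}
H=\mathcal R(f+G),
\end{equation}
where $\mathcal R$ maps constants to constants, and $O(x^\zeta)$ to $O(x^\zeta)$ for $-\g\le\zeta\le\a$.

We have $|H|\le C(x^{-\beta}+x^\g)$. By \eqref{num}, $|f|+|G|\le Cx^{-\g/2}$ for $x\le R$. For $x\ge R$, the first assumption and $Q_0^2=2IQ_0$ give
\begin{equation}\label{f}
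|f|\le x^{-\g}H^2+Cx^{-\g/2}+\eta x^\nu .
\end{equation}
Let $\omega=x^{-\g/2}+x^{\g/4}+\eta x^\nu$ and $X=\sup|H|/\omega<\infty$. By the second assumption, $x^{-\g}H^2\le\e_1X\omega+C\eta x^\nu$ for $x\ge R$. Integrating $xG'=f$ from $R$ and using \eqref{inv}, we get $X\le C(\a,\nu)\e_1X+C$. So $X\le C$ if $\e_1$ is small.

For $x\ge R$ we now have $|H|\le C\min\{x^\g,\,x^{\g/4}+\eta x^\nu\}$. Hence \eqref{f} gives $|f|\le C(x^{-\g/2}+\eta x^\nu)$, and this holds for all $x>0$. Split $f=f_1+f_2$ accordingly, and integrate $f_1$ from $\infty$ and $f_2$ from $0$. This yields $G=G_\infty+O(x^{-\g/2}+\eta x^\nu)$ with $|G_\infty|\le C$. The conclusion follows from \eqref{inv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
\emph{Asymptotics.} Let $V\in\St$, $V\ne0$. By Lemma~\ref{inner}(i), $\liminf_{x\to\infty}g>0$. By Lemma~\ref{rig}, $V_r\to Q_0$ as $r\to\infty$. Lemma~\ref{exp}, with $\eta\to0$, then gives a number $\mu$ such that
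$$
V=Q_0+\mu x^\beta+O(x^{\beta-\g/2}).
$$

\emph{Ordering and uniqueness.} Let $V_1,V_2$ have coefficients $\mu_1\le\mu_2$. Put $f=V_1-V_2$ and $P=(V_1+V_2)/2$, so that $\Lambda f=(Pf)'$. Choose $0<s<\g/2-\beta$. Then $x^sf_+\to0$ at $0$ and at $\infty$. At a positive maximum of $x^sf$, Lemma~\ref{rig} and $xP'\le P$ would give
$$
\lambda(-s)x^{-\a}f\le\Lambda f=(P'-sP/x)f\le(1-s)\lambda_0x^{-\a}f,
$$
contrary to \eqref{neg}. So $V_1\le V_2$, and $\mu$ determines $V$.

If $\mu>0$, then $V\ge Q_0$ and $V\ne Q_0$, so $V(0+)>0$ by Lemma~\ref{rig}. If $\mu<0$, then $V(0+)=0$ and, by the same lemma, $\inf g=0$. Thus $V'(0+)<\infty$ by Lemma~\ref{inner}(ii). Since $V_r$ has the coefficient $\mu r^{-\g}$, it remains to find one steady state for each sign of $\mu$.

\emph{Existence.} We first produce a point mass by the method of characteristics, as in \cite{ADV}. Along $X'=-v(X,t)$, the quantity $v(X,t)-\frac C{1-\a}X^{1-\a}$ is nondecreasing, by \eqref{IV}. For the datum $Au_0$ with $A$ large and $X(0)=1$, it is initially positive. Then $X$ reaches $0$ at a finite time, and at that time $m>0$.

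Take such a solution. Since $m$ is continuous, there are bounded times $t_n$ with $0<m(t_n)\to0$. Applying (C) with $r_n^{1-\a}=m(t_n)$, we get $V\in\St$ with $V(0+)=1$.

Next, let $T$ be the first time which is not regular. It is singular, so $g(\cdot,T)>c_0$ on $(0,\delta_0]$, whereas $g(0+,t)=0$ for $t<T$. Hence there are $t_n\nearrow T$ and $r_n\to0$ with $g(r_n,t_n)=c_0/2$. Now (C) gives $V\in\St$ with $0<V(1)<\kappa$, and so $\mu<0$.
\end{proof}

\section{Blowup and aggregation}\label{sec5}

\subsection{Behaviour near a singular time}

We put
$$
\ell(t)=|\mu(t)|^{1/\g},\qquad H(x,t)=x^{-\beta}\big(v(x,t)-Q_0(x)\big).
$$
Note that $Q_\mu(x)=\ell^{1-\a}Q_{\pm1}(x/\ell)$ if $\mu=\pm\ell^\g\ne0$. By \eqref{num} we may fix $\sigma\in(0,\beta)$ such that
\begin{equation}\label{par}
q:=1-\a+\sigma,\quad \nu:=\a-\beta-\sigma\quad\text{satisfy}\quad q+\sigma+\beta<\tfrac12<\nu .
\end{equation}
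Then $\nu-\g=\a-q>0$.

\begin{lem}\label{time}
We have $|v_t|\le Cx^{-\sigma}$ for $x>0$. For $x\le1$,
$$
|u_t|\le Cx^{-1-\sigma},\qquad|v_{tt}|\le Cx^{-q-\sigma}.
$$
\end{lem}

\begin{proof}
For solutions, \eqref{peq} becomes $g(p-\lambda_0)=\mathcal Bp+x^{2\a-1}v_t$. By Proposition~\ref{key},
\begin{equation}\label{halo}
|p-\lambda_0|\le C(g^{-1}+g^{-\theta})\qquad(x\le1).
\end{equation}
We deduce that $p\le\lambda_0+o(1)$ as $x\to0$, uniformly. Indeed, along sequences on which $g\to\infty$ we use \eqref{halo}, and along those on which $g$ is bounded we use (C) and Lemma~\ref{rig}. By \eqref{neg} and $xu\le v$, for each $s\in(0,1)$ there is $\delta>0$ such that
$$
-Lx^{-s}\ge\big(\lambda(-s)-(1-s)p\big)x^{-s-\a}\ge cx^{-s-\a}\qquad\text{on }(0,\delta).
$$
Lemma~\ref{loc} with $W=x^{-\sigma}$ gives the bound on $v_t$ for $x<\delta$. For $x\ge\delta$ it follows from $|v_t|\le C(x^{-1}+x^{-\a})$.

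The function $u_t$ satisfies $f_t=vf_x+2uf-zv_t-\p_x\Lambda v_t$. By \eqref{k2}, Lemma~\ref{grad} applies to $G(x,t)=r^\sigma v_t(rx,r^\a t)$ with $P=v_r$, $r\le1$. It gives $|u_t|\le C(1+x^{-1-\sigma})$. The same bound follows for $v_{tt}=(vv_t)_x-\Lambda v_t$. Finally,
$$
(\p_t-L)v_{tt}=2v_tu_t=O(x^{-1-2\sigma}),
$$
and Lemma~\ref{loc} applies with $W=x^{-q-\sigma}$ and $\omega=x^{-1-2\sigma}$.
\end{proof}

\begin{lem}\label{conv}
The ratios $v/Q_{\mu(t)}$ and $u/Q'_{\mu(t)}$ tend to $1$ as $x+\ell(t)\to0$, uniformly in $t\in[t_1,N]$ and in data satisfying \eqref{adm}.
\end{lem}

\begin{proof}
Take sequences of solutions, times and points with $x+\ell\to0$. We may assume that $\mu$ has a fixed sign or vanishes, and that $x/\ell$ has a limit in $[0,\infty]$.

If $\mu\ne0$, then $\ell^{\a-1}v(\ell\,\cdot,t)\to Q_{\pm1}$. Indeed, by (C) any limit belongs to $\St$. For $\mu>0$ it takes the value $a_+$ at $0+$. For $\mu<0$ it vanishes at $0+$ and has slope $a_-$ there, by Lemma~\ref{inner}(ii) and $g(y)\le a_-(y/\ell)^\a$. This settles the case in which $x/\ell$ has a finite positive limit.

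Let $x/\ell\to0$. For $\mu<0$, Lemma~\ref{inner}(ii) and \eqref{ode} give $v\sim xu\sim xu(0+)$. For $\mu>0$, \eqref{k2} and \eqref{halo} give $v\sim m$ and $u\sim\lambda_0x^{-\a}$. The same relations hold for $Q_\mu$.

Let $x/\ell\to\infty$ or $\ell=0$. By Lemma~\ref{inner}, $g\ge c$ on $(\ell,\delta_0]$. So any limit in (C) at the scale $x$ vanishes at $0+$ and has $\inf g>0$. By Lemma~\ref{rig} it is $Q_0$, which is also the limit of the rescaled $Q_\mu$.
\end{proof}

\begin{lem}\label{two}
If $\ell=\ell(t)$ is small enough, there is a number $\Theta(t)$ such that
\begin{equation}\label{HT}
|H(x,t)-\Theta(t)|\le C\big(|\mu(t)|(\ell/x)^{\g/2}+x^\nu\big)\qquad(x>0).
\end{equation}
Here $\Theta(t)=0$ if $\mu(t)=0$, and otherwise $\Theta(t)/\mu(t)\to1$ uniformly as $\ell\to0$.
\end{lem}

\begin{proof}
By Lemma~\ref{conv}, there are $R$ and $\delta$ such that $|g-\kappa|\le\e_1$ for $R\ell\le x\le\delta$. For $x\ge\delta$ we have $|g-\kappa|\le Cx^{\nu-\g}$. By Lemma~\ref{time},
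$$
|v^2-m^2-2Iv|\le Cx^{1-\sigma}=Cx^{1-\a+\beta+\nu}.
$$
So, for small $r>0$ with $r\ge\ell$, Lemma~\ref{exp} applies to $V=r^{\a-1}v(r\,\cdot,t)$ with $\eta=Cr^{\nu-\g}$. In the original variables it gives
$$
|H(x,t)-\Theta|\le C\big(r^\g(r/x)^{\g/2}+x^\nu\big),\qquad|\Theta|\le Cr^\g .
$$
If $\ell=0$, let $r\to0$. Otherwise take $r=\ell$. In the latter case evaluate at $x=R'\ell$, divide by $\ell^\g$, and let first $\ell\to0$ and then $R'\to\infty$. Lemma~\ref{conv} and the asymptotics of $Q_{\pm1}$ show that $\Theta/\mu\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Choose $N\ge t_0+1$ such that \eqref{adm} holds; then $t_0>2t_1$. Let $|t-t_0|\le\tau$, with $\tau$ small. By Lemma~\ref{two}, $H(x,t_0)=O(x^\nu)$. Hence, by Lemma~\ref{time},
$$
|g(x,t)-\kappa|\le C(x^{\a-q}+\tau x^{-q}).
$$
So $\kappa/2\le g\le2\kappa$ at $x=C'\tau^{1/q}$, if $C'$ is large. Since $m\le v(x,t)$, and $v(x,t)\le xu(0+,t)$ when $m=0$, it follows that
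\begin{equation}\label{rough}
\ell(t)\le C\tau^{1/q}.
\end{equation}
Part (a) is now a consequence of Lemma~\ref{conv}.

To prove (b), put $\rho(x)=x^{-\beta}v_t(x,t_0)$ and take $x\in[\tau^2,2\tau^2]$. Taylor's formula, Lemma~\ref{time} and \eqref{par} give, for some $\e=\e(\a)>0$,
\begin{equation}\label{tay}
H(x,t)=(t-t_0)\rho(x)+O(x^\nu+\tau^2x^{-q-\sigma-\beta})=(t-t_0)\rho(x)+O(\tau^{1+\e}).
\end{equation}
Since $1/q>2$, \eqref{rough} and \eqref{HT} give, after decreasing $\e$,
\begin{equation}\label{mat}
H(x,t)=\Theta(t)\big(1+O(\tau^\e)\big)+O(\tau^{1+\e}).
\end{equation}
The number $\Theta(t)$ does not depend on $x$. Taking $t=t_0+\tau$ and comparing \eqref{tay} with \eqref{mat}, we obtain
$$
|\rho(x')-\rho(x)|\le C\tau^\e(1+|\rho(x)|),\qquad x,x'\in[\tau^2,2\tau^2].
$$
Iterating over dyadic scales, we see first that $\rho$ is bounded near $0$, and then that $\rho(x)=\rho_0+O(x^{\e/2})$ for some $\rho_0$. Thus there is $\tau_0>0$, depending only on $\a$ and $N$, such that
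\begin{equation}\label{lin}
H(\tau^2,t)=(t-t_0)\rho_0+O(\tau^{1+\e})\qquad\text{for }|t-t_0|\le\tau\le\tau_0 .
\end{equation}
With $\tau=|t-t_0|$, \eqref{mat} and Lemma~\ref{two} give $\mu(t)=\rho_0(t-t_0)+o(\tau)$. This is (b). The two displayed formulas follow from the definition of $\mu$ and from \eqref{halo}, which shows that $u$ is unbounded when $m>0$.
\end{proof}

\subsection{Generic initial data}

We first show that a change of amplitude is felt at order $x^\beta$.

\begin{lem}\label{trans}
Let $v$ and $\tilde v$ have data $u_0$ and $(1+a)u_0$, $a>0$, both satisfying \eqref{adm}. If $t_0\le N$ is a singular time of $v$, then
$$
\tilde v(x,t_0)-v(x,t_0)\ge c\,a\,x^\beta\qquad(0<x\le1).
$$
\end{lem}

\begin{proof}
Since $(1+a)v$ is a subsolution of \eqref{bur}, Lemma~\ref{comp} gives $\psi:=\tilde v-v\ge av$. Moreover, $\psi_t=\tilde v\psi_x+u\psi-\Lambda\psi$.

Let $\vartheta=(\a-q)/2$. We have $v(x,t_0)=Q_0(1+O(x^{2\vartheta}))$. Interpolation with the bound on $z$ gives $u(x,t_0)=Q_0'(1+O(x^\vartheta))$ for $x\le1$. For $t_1\le t\le t_0$ and $\tau=t_0-t$, Lemma~\ref{time} then yields
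\begin{equation}\label{err}
|v/Q_0-1|+|u/Q_0'-1|\le C(x^\vartheta+\tau x^{-q})\qquad(x\le1).
\end{equation}
Put
$$
W=x^\beta(1+Dx^\vartheta-D\tau x^{-q}),\qquad L_0f=(Q_0f)_x-\Lambda f .
$$
We have $L_0x^b=-\Phi(b)x^{b-\a}$ and $\beta-q>\a-1$. By Lemma~\ref{root},
$$
L_0W\ge cDx^{\beta-\a}(x^\vartheta+\tau x^{-q}).
$$
Consider points where $W>0$ and $Dx^\vartheta\le1$. There $W_x>0$ and $W+xW_x\le Cx^\beta$, with $C$ independent of $D$. By \eqref{err}, we can fix $D$ so large that $LW\ge x^{\beta+\vartheta-\a}$ at these points. On the other hand, $W_t=Dx^{\beta+2\vartheta-\a}$.

Let $\underline W=W_+{\bf 1}_{(0,1]}$. Where $W>0$ and $x\le1/2$, we have $\Lambda\underline W\le\Lambda W+Cx$. Since $\tilde v\ge v$, there is $\delta>0$ such that
$$
\underline W_t\le\tilde v\,\underline W_x+u\underline W-\Lambda\underline W\qquad\text{where }W>0\text{ and }x<\delta .
$$
Also, $\underline W\le Cv$ for $x\ge\delta$. The same holds at $t=t_1$, because $\underline W(\cdot,t_1)$ vanishes on a fixed neighbourhood of $0$. Lemma~\ref{comp}, with $P=\tilde v$ and $E=u$, gives $\psi\ge ca\underline W$. Take $t=t_0$.
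\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
\emph{Large times.} Let $Q_0(R)=M$ and $\bar v=a+Q_0/2$ with $a\ge0$. Since $\lambda(1-\a)<\lambda_0$ and $\a>1/2$,
$$
\bar v\bar v_x-\Lambda\bar v\le-\tfrac\kappa4\lambda(1-\a)x^{1-2\a}\le-c_M\qquad\text{on }(0,R).
$$
With $a(t)=(M/2-c_Mt)_+$, Lemma~\ref{comp} gives $v\le\bar v$. So $v\le Q_0/2$ for $t\ge T_*(M)=M/(2c_M)$. By Theorem~\ref{th2}(a), all these times are regular. From now on we take $N\ge T_*+1$.

\emph{Nondegenerate data.} The singular times form a compact set. For nondegenerate data they are isolated, hence finite in number. The function $\mu$ changes sign at each of them, and keeps its sign between them because $\{\mu<0\}$ and $\{\mu>0\}$ are open. It is negative for small and for large times. This proves the last assertion of the theorem. The creation of a point mass for large $A$ was shown in the proof of Theorem~\ref{th1}.

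\emph{Openness.} By \eqref{lin}, a singular time $t_0$ with $\mu'(t_0)=0$ satisfies
\begin{equation}\label{deg}
|H(\tau^2,t)|\le C\tau^{1+\e}\qquad\text{for }|t-t_0|\le\tau\le\tau_0 .
\end{equation}
Conversely, \eqref{deg} implies $g(0+,t_0)=\kappa$, so that $t_0$ is singular, and then $\rho_0=0$. The constants are locally uniform in the data. By \eqref{dep}, condition \eqref{deg} passes to limits of data and of times. So the degenerate data form a closed set.

\emph{Almost every amplitude.} Fix $u_0$ and a compact interval of amplitudes in $(0,\infty)$, and choose $N$ accordingly. Suppose that the amplitudes $A<\tilde A$ have singular times $t_0$ and $\tilde t_0$ at which $\mu'$ vanishes, with $|t_0-\tilde t_0|\le\tau\le\tau_0$. By Lemma~\ref{trans} and \eqref{deg},
$$
c(\tilde A-A)\le\tilde H(\tau^2,t_0)-H(\tau^2,t_0)\le C\tau^{1+\e}.
$$
Divide $[0,N]$ into $O(1/\tau)$ intervals of length $\tau$. We see that the degenerate amplitudes are covered by $O(1/\tau)$ intervals of length $C\tau^{1+\e}$. Letting $\tau\to0$ shows that they have measure zero. Density follows by taking $A$ close to $1$.
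\end{proof}

\subsection{The case $\a<2/3$}\label{small}

\begin{proof}[Proof of Theorem~\ref{th4}]
Consider the classical solution, which exists as long as $a(t)=u(0,t)=\|u(t)\|_\infty$ is finite. Let
$$
Z(t)=A\|u_0''\|_\infty\exp\Big(4\int_0^ta\Big).
$$
Since $v\le ax$, $u\le a$ and $\Lambda x=0$, the function $Z(t)x$ is a supersolution of \eqref{zeq}. Hence $z\le Zx$, and $0\le a-u\le\min\{a,Zx^2/2\}$. It follows that
$$
0\le\Lambda u(0,t)\le Ca^2\varrho,\qquad\varrho:=Z^{\a/2}a^{-1-\a/2}.
$$
From $a'=a^2-\Lambda u(0,t)$ we obtain
$$
a^2(1-C\varrho)\le a'\le a^2,\qquad \varrho'\le a\varrho\Big(\frac{3\a}2-1+C\varrho\Big).
$$
The initial value $\varrho(0)$ is proportional to $1/A$. For large $A$ we therefore have $\varrho'\le-ca\varrho$ and $a'\ge a^2/2$ throughout. So $T<\infty$. Since $a\ge1/(T-t)$, we get $\varrho\to0$. Thus $(1/a)'\to-1$ as $t\to T$, which proves the theorem.
\end{proof}

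\end{document}
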